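\documentclass[aps,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Am}{\mathcal A}

\begin{document}

\title{Correlation time in the Bak-Sneppen model:\\ rigorous finite-size scaling and the failure of Gumbel universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytically the correlation time of the stationary Bak-Sneppen model, the time needed to replace all $L$ species. For the original model on a ring, and for its anisotropic and stochastic variants, we prove that the mean, the standard deviation, the mode, and the inverse peak probability agree up to constant factors. Contrary to what numerical fits suggest, the distribution stays a positive distance away from every generalized extreme value law, including the Gumbel law. For the anisotropic model we prove a complete data collapse on a scale $L^{\alpha}$ with $5/3<\alpha<7/4$. The same analysis shows that its critical avalanche exponent exists, which was an open question. The random-neighbor model does obey the Gumbel law, with mean of order $L\ln L$ and standard deviation of order $L$.
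\end{abstract}

\maketitle

\section{Introduction}

A critical system has no time scale of its own, so its memory is limited only by its size. In self-organized criticality~\cite{BTW}, the dynamics produces this situation without tuning. The Bak-Sneppen (BS) model~\cite{BS} is the standard example with extremal dynamics. A natural measure of its memory is the correlation time $T$, after which none of the species present at a given instant survives.

Chhimpa, Singh, and Yadav~\cite{CSY} simulated $T$ in the BS model, three of its variants, and the Robin Hood model. Assuming a scaling form, they argued that one exponent governs the mean, the standard deviation, the mode, and the peak probability. They fitted the collapsed distributions by the Gumbel law, or by a generalized extreme value (GEV) law with a small positive shape parameter, and read this as a sign of universality. The Gumbel law is indeed familiar from cover times of random searches~\cite{Chupeau}.

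Analytical work has concentrated on avalanches. Their hierarchy was described in Refs.~\cite{PMB,Maslov} and made rigorous by Meester and Znamenski~\cite{MZ}. H\'enard~\cite{HenardZd} recently proved that the avalanche transition is sharp and identified the limiting fitness distribution. For the anisotropic model, Maslov \emph{et al.}~\cite{MDMZ} found a closed equation for the avalanche range. Their numerical solution gives a critical tail exponent $0.299(3)$. H\'enard~\cite{Henard} proved that this tail is at least $cn^{-1/2}$ and that its exponent, if it exists, is at most $1/3$. He left the existence open. We know of no earlier theorem on the scaling of $T$.

In another context, recursions that randomly add two copies of a variable or take their minimum describe distances in random series-parallel graphs and Pemantle's min-plus tree~\cite{HJ,AC,CDDS,DHLZ,Mendonca}. We find that the anisotropic avalanche equation is a small perturbation of a continuous-time recursion of this kind.

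We prove the scaling relations of Ref.~\cite{CSY} for the three local BS models without assuming a scaling form, and we show that no GEV law describes their large-size limit. For the anisotropic model we also prove that the exponent and the scaling function exist. For the random-neighbor model we derive the Gumbel law.

Section~\ref{sec:models} defines the models and their avalanches. Section~\ref{sec:results} states the results and gives the main arguments, and Sec.~\ref{sec:summary} summarizes them. The appendices complete the proofs.

\section{Models}\label{sec:models}

\subsection{Bak-Sneppen model and its variants}

Each site of a ring of $L$ sites carries a fitness. At every step, the site $x$ of least fitness and some partner sites receive fresh independent values. The partners are both sites $x\pm1$ in the BS model, and the site $x+1$ in the anisotropic (aBS) model~\cite{MDMZ}. The stochastic (sBS) model~\cite{Manna} picks one of $x\pm1$ by a fair coin. We call these three models \emph{local}. The random-neighbor (rBS) model~\cite{FSB} picks one of the other $L-1$ sites uniformly. Only the order of the fitnesses matters, so we draw them from the exponential law of mean one.

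We start the system in its stationary state. Let $T(n)$ be the number of steps after time $n$ needed to refresh every site, and put $T=T(0)$. The completion time $n+T(n)$ is nondecreasing in $n$. As in Ref.~\cite{CSY}, $\langle T\rangle=\E T$ is the mean, $\sigma_T^2$ is the variance, $P_L(n)=\Pb(T=n)$, and $\mu$ is any maximizer of $P_L$.

The constants $c,C>0$ may change from line to line. They depend neither on $L$ nor on the level introduced below. We write $x\asymp y$ for $cy\le x\le Cy$, and $x\sim y$ for $x/y\to1$.

\subsection{Avalanches}\label{sec:aval}

Consider a local model on the ring or on $\mathbb Z$. An avalanche of level $b$ begins with an update made when all fitnesses exceed $b$. It ends as soon as they all exceed $b$ again. Let $D$ be its duration and $A$ its range, the set of refreshed sites seen from the origin of the avalanche. On $\mathbb Z$ we write $A=[-r_-,r]$ and $a=|A|$. Ring and line avalanches coincide until the range has $L$ sites, in which case we call the avalanche \emph{spanning}. Avalanche quantities refer to $\mathbb Z$ unless the ring is mentioned.

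We use two standard facts~\cite{Maslov,MZ,HenardZd}. Both hold in all local models for the same reason: an avalanche reveals nothing about the values it leaves behind, except that they exceed $b$.

\emph{Renewal.} Successive avalanches on the ring are independent and identically distributed (i.i.d.). Each leaves on its range the values $b$ plus i.i.d.\ exponentials, independent of its sequence of updates. The excesses over $b$, observed between avalanches, therefore follow an extremal dynamics with the random update set $A$. We call it the \emph{coarse dynamics}. In the stationary state of the original model, the avalanche in progress is biased by its duration.

\emph{Grafting.} As $b$ increases, each $x\in A$ triggers at rate one the jump
\begin{equation}
(A,D)\longmapsto\big(A\cup(x+A'),\,D+D'\big),
\label{eq:graft}
\end{equation}
where primes denote an independent avalanche of the current level.

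Put $R=\E a$, and let $b_c$ be the supremum of the levels at which all moments of $D$ are finite. An avalanche of level $b+\delta$ is dominated by a Galton-Watson tree of level-$b$ avalanches with mean offspring at most $\delta R$. Hence $b_c\ge b+1/R(b)$, and $s=\int_0^bR(b')\,db'$ maps $[0,b_c)$ onto $[0,\infty)$. We label levels by $s$ and write a dot for $d/ds$. In this variable each site grafts at rate $1/R$, and Eq.~(\ref{eq:graft}) gives the known identity $\E D=e^s$~\cite{PMB,MZ}.

\section{Results}\label{sec:results}

\begin{theorem}\label{th:local}
For each local model there is a scale $t_L$ with the following properties.
\begin{enumerate}
\item[(a)] $\langle T\rangle\asymp\sigma_T\asymp\mu\asymp 1/P_L(\mu)\asymp t_L$, and $\Pb(T>xt_L)\le Ce^{-cx}$ for $x\ge0$.
\item[(b)] Every sequence $L\to\infty$ has a subsequence along which $\sup_n|t_LP_L(n)-f(n/t_L)|\to0$, for some smooth probability density $f$.
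\item[(c)] For all large $L$ and every GEV distribution function $G$, of any location, scale, and shape, $\sup_x|\Pb(T\le x)-G(x)|\ge c$.
\item[(d)] In the BS and sBS models, $cL^{2+\delta}\le t_L\le CL^{3-\delta}$ for some $\delta>0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:abs}
In the aBS model there are an exponent $\alpha\in(5/3,7/4)$ and a smooth probability density $f$ such that
\begin{equation}
\lim_{L\to\infty}\ \sup_n\big|L^\alpha P_L(n)-f(n/L^\alpha)\big|=0 .
\label{eq:collapse}
\end{equation}
All moments of $T/L^\alpha$ converge. At the critical level $b_c$, the avalanche range satisfies $\Pb(r\ge n)\sim Cn^{-(2-\alpha)}$.
\end{theorem}

\begin{theorem}\label{th:rbs}
In the rBS model, $\Pb(T\le L\ln L+xL)\to\exp(-e^{-x})$ for every $x$. Moreover, $\langle T\rangle=L(\ln L+\gamma)+o(L)$ and $\sigma_T\sim\pi L/\sqrt6$, where $\gamma$ is Euler's constant.
\end{theorem}

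Table~\ref{tab} compares these statements with the fits of Ref.~\cite{CSY}. The fitted aBS exponents exceed $7/4$, so they are not the asymptotic ones. Theorem~\ref{th:abs} and the estimate of Ref.~\cite{MDMZ} give $\alpha\approx1.70$. For the rBS model, $L(\ln L+\gamma)$ has logarithmic slope $1.25$ at $L=2^5$, which is consistent with the gap between the two fitted exponents.

\begin{table}[h]
\centering
\begin{tabular}{|c|cc|c|c|}
\hline
Model&Fit for $\langle T\rangle$&Fit for $\sigma_T$&Proved growth&Limit law\\
\hline
BS&2.53(2)&2.50(3)&between $L^{2+\delta}$ and $L^{3-\delta}$&no subsequential limit is GEV\\
sBS&2.30(8)&2.2(1)&between $L^{2+\delta}$ and $L^{3-\delta}$&no subsequential limit is GEV\\
aBS&1.82(2)&1.78(1)&$L^\alpha$ with $5/3<\alpha<7/4$&exists and is not GEV\\
rBS&1.28(2)&1.06(2)&$\langle T\rangle\sim L\ln L$, $\sigma_T\asymp L$&Gumbel\\
\hline
\end{tabular}
\caption{Exponents fitted in Ref.~\cite{CSY} and the results proved here.}
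\label{tab}
\end{table}

\subsection{Length and time scales}

With $V_k=\E r^k$, define
\begin{equation}
\ell=(V_3/R)^{1/2},\qquad w=R/\ell,\qquad t=e^s/w .
\end{equation}
The following lemmas are proved in Appendix~\ref{app:aval}. They say that a fraction of order $w$ of the avalanches have size of order $\ell$ and duration of order $t$, and that the range does not determine the duration.

\begin{lemma}\label{lem:mom}
We have $0\le\dot R/R\le1/2$, $\ 1/4\le\dot\ell/\ell\le C$, and $\dot\ell/\ell\le\dot t/t\le5\dot\ell/\ell$. For integers $p,k\ge0$ with $p+k\ge1$,
\begin{equation}
\E[D^pa^k]\le C_{p,k}\,w\,t^p\ell^k .
\label{eq:mom}
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:large}
For every $K$ there is $c_K>0$ such that $\Pb(r\ge K\ell)\ge c_Kw$ for all $s\ge1$.
\end{lemma}

\begin{lemma}\label{lem:chi}
Let $\chi_\theta(A)=|\E[e^{i\theta D}\mid A]|$. For every $0<|\theta|\le\pi$ there is a level with $t\asymp1/|\theta|$ at which $\E\chi_\theta(A)\le1-cw$.
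\end{lemma}

\begin{lemma}\label{lem:sym}
In the BS and sBS models, $c\ell^{2+\delta}\le t\le C\ell^{3-\delta}$ for some $\delta>0$.
\end{lemma}

We define $t_L$ as the value of $t$ at the level where $\ell=L$. Theorem~\ref{th:local}(d) is then Lemma~\ref{lem:sym}.

\subsection{Scaling of the correlation time in the local models}

\emph{Durations on the ring.} By grafting, the mean duration on the ring is $\bar D=\exp\int_0^b\E\min(a,L)\,db'$. Since $(a-L)_+\le a^2/L$, Lemma~\ref{lem:mom} gives
\begin{equation}
e^{s-C\ell/L}\le\bar D\le e^s .
\label{eq:Dbar}
\end{equation}
Put $\tau=Le^s/R=tL/\ell$, and let $y=\E e^{zD}-1$ on the ring, with $z>0$. The ring range has at most $L$ sites, so $\dot y\le y+Ly^2/R$. (To justify this, first truncate $D$; truncation is subadditive. A similar inequality for the range appears in Ref.~\cite{Henard}.) Thus $e^s/y$ has derivative at least $-\tau$. Also $\int_0^s\tau\le2\tau$, because $\dot\tau\ge\tau/2$. Hence, on the ring,
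\begin{equation}
\E e^{zD}-1\le2e^s(e^z-1)\qquad\text{whenever } 0<e^z-1\le1/(4\tau).
\label{eq:exp}
\end{equation}

\emph{The tail of $T$.} Take the level with $\ell=L$, so that $\tau=t_L$. By Lemma~\ref{lem:large} and Markov's inequality, an avalanche spans with probability $p\asymp w$. By Eq.~(\ref{eq:exp}), we can choose $z\asymp1/t_L$ with $y\le p/2$. The ends of the spanning avalanches cut time into i.i.d.\ cycles, whose length $Z$ satisfies
\[
\E e^{zZ}=\frac{\E[e^{zD};\text{spanning}]}{1-\E[e^{zD};\text{not spanning}]}\le\frac{p+y}{p-y}\le3,
\qquad \E Z=\frac{\bar D}{p}\ge ct_L .
\]
Now $T$ is at most the length of the current, size-biased cycle plus that of the next one. This proves
\begin{equation}
\Pb(T>xt_L)\le Ce^{-cx}.
\label{eq:tail}
\end{equation}

\emph{The characteristic function of $T$.} We claim that for every $j$,
\begin{equation}
|\E e^{i\theta T}|\le C_j(1+|\theta|t_L)^{-j},\qquad|\theta|\le\pi .
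\label{eq:fourier}
\end{equation}
We may assume that $|\theta|t_L$ is large. Take the level given by Lemma~\ref{lem:chi}. By Lemma~\ref{lem:mom}, $L/\ell\ge c(|\theta|t_L)^{1/5}$.

Number the avalanches $0,1,2,\dots$, starting from the one in progress. Condition on avalanche $0$, on the state at its end, and on the ranges of the later avalanches together with the values they leave behind. This fixes all origins, and hence the index $n$ of the avalanche that completes the cover. The later avalanches remain independent, each with its law given its range. Since $T$ contains $D_1+\dots+D_{n-1}$ as a conditionally independent summand, for every $k$ we have
\begin{equation}
|\E e^{i\theta T}|\le\Pb(n\le k)+\big[\E\chi_\theta(A)+\Pb(a\ge L)\big]^k .
\label{eq:split}
\end{equation}
The term $\Pb(a\ge L)\le Cw(\ell/L)^2$ accounts for the difference between the ring and the line.

Choose $k=\lfloor L/(4R)\rfloor$. Then $k\asymp L/R$, because $R^3\le\E a^3\le CR\ell^2$ gives $R\le C\ell$. The second term of Eq.~(\ref{eq:split}) is therefore at most $e^{-cL/\ell}$.

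If $n\le k$, then $a_0\ge L/2$ or $a_1+\dots+a_k\ge L/2$. By Eqs.~(\ref{eq:mom}) and (\ref{eq:Dbar}), the first event has probability
\[
1-\E[D;a<L/2]/\bar D\le e^{-s}\,\E[D;a\ge L/2]\le C_j(\ell/L)^j .
\]
The sum in the second event has mean at most $L/4$. By Rosenthal's inequality, its central moment of order $2j$ is at most $C_j[(k\E a^2)^j+k\E a^{2j}]\le C_j(L\ell)^j$. So this event also has probability at most $C_j(\ell/L)^j$. As $j$ is arbitrary, Eq.~(\ref{eq:fourier}) follows.

\emph{Proof of Theorem~\ref{th:local}.} Fourier inversion gives $t_LP_L(n)=f_L(n/t_L)$, where
\[
f_L(x)=\frac1{2\pi}\int_{-\pi t_L}^{\pi t_L}e^{-iux}\,\E e^{iuT/t_L}\,du .
\]
By Eq.~(\ref{eq:fourier}), $f_L$ and each of its derivatives are bounded uniformly in $L$. In particular $P_L(\mu)\le C/t_L$, which forces $\langle T\rangle,\sigma_T\ge ct_L$. Equation~(\ref{eq:tail}) gives the three reverse inequalities.

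Next, $f_L(0)=0$, $f_L(\mu/t_L)\ge c$, and $f_L$ is uniformly Lipschitz. Hence $\mu\ge ct_L$ and $\Pb(T\ge\mu)\ge c$. The latter bound and Eq.~(\ref{eq:tail}) give $\mu\le Ct_L$. This proves (a).

The laws of $T/t_L$ are tight. Along any convergent subsequence, Eq.~(\ref{eq:fourier}) and dominated convergence give (b).

Each limit law lives on $[0,\infty)$ and has an exponential moment. No GEV law has both properties, and Appendix~\ref{app:gev} turns this into the uniform bound (c). \qed

\subsection{The anisotropic model}

Here $r_-=0$. The tail $u_n=\Pb(r\ge n)$, $n\ge0$, obeys at every level the closed equation~\cite{MDMZ,Henard}
\begin{equation}
\frac{du_n}{db}=\sum_{x=0}^n(u_x-u_n)\,u_{n-x}.
\label{eq:u}
\end{equation}
Let $X_s$ have the law $\nu_n=u_n/R$, and put $\kappa=\sum_n\nu_n^2\le1/R\le1/2$. Summing Eq.~(\ref{eq:u}) gives $\dot R/R=(1-\kappa)/2$. Hence $R\sim R_\infty e^{s/2}$ for a constant $R_\infty$.

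Write $\nu*\nu$ and $\nu\wedge\nu$ for the laws of the sum and the minimum of two independent copies. Since $(\nu\wedge\nu)_n=2\nu_n\sum_{x>n}\nu_x+\nu_n^2$, Eq.~(\ref{eq:u}) becomes
\begin{equation}
\dot\nu=\nu*\nu+\tfrac12\,\nu\wedge\nu-\tfrac32\,\nu+\tfrac12(\kappa-\nu)\nu ,
\label{eq:summin}
\end{equation}
where the last product is pointwise. Up to this last term, of relative size $1/R$, the variable is replaced by a sum at rate $1$ and by a minimum at rate $1/2$. Appendix~\ref{app:summin} uses this to prove the following.

\begin{lemma}\label{lem:profile}
There are $v\in[1/2,1]$ and a positive variable $X$ such that $e^{-vs}X_s\to X$ in law and in all moments. Put $q=1/(2v)$. Then $F(x)=\Pb(X\le x)\le Cx^q$, and $X$ has a positive density $\nu_*$ on $(0,\infty)$ with $x^{1-q}\nu_*(x)$ nonincreasing. For an independent copy $X'$ and $0<p\le1$,
\begin{equation}
(vp+\tfrac32)\,\E X^p=\E(X+X')^p+\tfrac12\,\E\min(X,X')^p .
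\label{eq:identity}
\end{equation}
\end{lemma}

Since $\ell^2\sim3\E X_s^2$, the lemma gives $\ell\sim Ce^{vs}$. Therefore
\begin{equation}
t_L\sim CL^\alpha,\qquad\alpha=1+q .
\label{eq:alpha}
\end{equation}

\emph{Bounds on the exponent.} Like Ref.~\cite{Henard}, we combine a mixture representation with a moment identity. The variable $X^q$ has a nonincreasing density. Hence $X=U^{1/q}Y$ in law, with $U$ uniform on $[0,1]$ and independent of $Y$.

Condition on $Y$, on $Y'$, on which of $X,X'$ is larger, and on the larger value $M$. The ratio of the smaller to the larger is then distributed as $zU^{1/q}$ for some $z\in(0,1]$. Using $\E U^{p/q}=q/(q+p)$, we can write Eq.~(\ref{eq:identity}) as $\E[M^pG_p(z)]=0$, where
\[
G_p(z)=\E(1+zU^{1/q})^p-\frac34-\frac p{4q}-\frac{z^p}4 .
\]
So $G_p$ cannot have a strict constant sign on $(0,1]$.

Suppose $q\le2/3$, and take $p=q$. The quantity $(1+zU^{1/q})^q$ is the $(1/q)$-norm of the vector $(1,z^qU)$. Thus $G_q$ is convex in $z^q$, and $G_q(0)=0$. Monotonicity of norms and the bound $(1+x)^{2/3}\le1+2x/3-x^2/9+4x^3/81$ give
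\[
G_q(1)\le\E(1+U^{3/2})^{2/3}-\frac54\le\frac4{15}-\frac1{36}+\frac8{891}-\frac14<0 .
\]
Then $G_q<0$ on $(0,1]$, a contradiction.

Suppose $q\ge3/4$, and take $p=1/2$. From $U^{1/q}\ge U^{4/3}$ and $\sqrt{1+x}\ge1+x/2-x^2/8$ we get
\[
G_{1/2}(z)\ge\frac1{12}+\frac{3z}{14}-\frac{3z^2}{88}-\frac{\sqrt z}4 .
\]
On $(0,1/2]$, the bound $\sqrt z\le1/3+3z/4$ leaves $3z/112-3z^2/88>0$. On $[1/2,1]$, the bound $\sqrt z\le3/8+2z/3$ leaves $-1/96+z/21-3z^2/88$, which is concave and positive at both ends. This is again a contradiction. Hence $2/3<q<3/4$.

\emph{The critical tail.} By Eq.~(\ref{eq:u}), $S_n=\sum_{x\le n}u_x$ satisfies $0\le dS_n/db\le S_n^2$. Also $b_c-b\le4/R$, because $dR/db\ge R^2/4$. Therefore
\[
0\le1/S_n(b)-1/S_n(b_c)\le4/R .
\]
Fix $x>0$ and choose the level by $n=xe^{vs}$. As $n\to\infty$, we have $n^q/S_n(b)\to x^q/[R_\infty F(x)]$ and $n^q/R\to x^q/R_\infty$. As $x\downarrow0$, the ratio $F(x)/x^q$ increases to a finite positive limit. Hence $S_n(b_c)\sim Cn^q$. Since $u_n$ is monotone in $n$, it follows that $u_n(b_c)\sim Cq\,n^{q-1}$.

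\emph{Data collapse.} Appendix~\ref{app:coarse} uses Lemma~\ref{lem:profile} and $q>2/3$ to show that $T/t_L$ converges in law. Together with Eq.~(\ref{eq:alpha}) and Theorem~\ref{th:local}(a,b), this gives Eq.~(\ref{eq:collapse}) and the convergence of moments. Theorem~\ref{th:abs} is proved. \qed

\subsection{The random-neighbor model}

We place $T$ between two coupon collector times. Let $\mathrm{Geo}(p)$ denote independent geometric variables of mean $1/p$. When $j$ sites are still untouched, the next step refreshes one of them with probability at least $j/L$. So $T$ is stochastically at most $T_+=\sum_{j\le L}\mathrm{Geo}(j/L)$.

For the lower bound, fix a small $\epsilon>0$. Call a fitness low if it lies below the quantile $(1+\epsilon)/2$. The number $Y$ of low sites is a Markov chain~\cite{deBoer} with jumps of size at most $2$. Put $y=1+\epsilon(L-1)$. The drift of $Y$ equals $(y-Y)/(L-1)$ for $Y\ge1$, and is at least this for $Y=0$.

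Stationarity of $(Y-y)^2$ now gives $\E(Y-y)^2\le2L$. The drift is at least $\epsilon/2$ for $Y\le y/2$, so stationarity of $e^{-zY}$, with $z$ small, gives $\Pb(Y=0)\le Ce^{-cL}$. Thus, outside an event of probability $O(1/L)$, at least $(1-2\epsilon)L$ sites are initially not low, and the minimum stays low for $L^2$ steps. During that time these sites can receive their first refresh only as partners. Outside the exceptional event we can therefore couple $T\ge\min(L^2,T_-)$, where
\[
T_-=\sum_{j\le(1-2\epsilon)L}\mathrm{Geo}\big(j/(L-1)\big).
\]

By the coupon collector theorem~\cite{ER}, $T_+/L-\ln L$ converges to the standard Gumbel law, and $T_-/L-\ln L$ converges to the same law shifted by $\ln(1-2\epsilon)$. Both have bounded moments of every order. The exceptional event contributes $O(L^{-1}\ln^kL)$ to the $k$th moment of the negative part of $T/L-\ln L$. Letting $\epsilon\to0$ proves Theorem~\ref{th:rbs}. \qed

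\section{Summary}\label{sec:summary}

In the three local BS models, a single scale controls the mean, the width, the mode, and the peak of the correlation time. A positive variable whose width is comparable to its mean cannot become Gumbel, and the exponential tail excludes a positive shape parameter. The good fits of Ref.~\cite{CSY} are therefore approximations whose error does not vanish with the system size. Of the four variants, only the random-neighbor model is Gumbel, and there the mean exceeds the width by a logarithm.

For the anisotropic model we have proved the full data collapse and tied its exponent to the critical avalanche tail. Its correlation time grows more slowly than $L^2$, while that of the symmetric models grows faster. For the BS and sBS models we have not proved that $\ln t_L/\ln L$ converges, or that the subsequential scaling function is unique. We have not treated the Robin Hood model, whose updates lack the renewal property used here.

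\appendix

\section{GEV distribution}\label{app:gev}

A GEV law with shape $\xi$ has the quantile function
\[
z(p)=z_0+\beta\,[(-\ln p)^{-\xi}-1]/\xi ,
\]
and the limit $\xi=0$ is the Gumbel law. For $\xi\le0$ the law charges the negative half-line. For $\xi>0$ it has a power-law tail. So no subsequential limit of $T/t_L$ is a GEV law.

If Theorem~\ref{th:local}(c) failed, some sequence of GEV laws would converge to such a limit. The limit has a density, so its quantile function is strictly increasing. At three of its continuity points $p_1<p_2<p_3$, the ratio $[z(p_3)-z(p_2)]/[z(p_2)-z(p_1)]$ would converge to a number in $(0,\infty)$. This ratio depends only on $\xi$, and tends to $0$ as $\xi\to-\infty$ and to $\infty$ as $\xi\to\infty$. Hence $\xi$ stays bounded. Along a subsequence $\xi$, $\beta$, and $z_0$ then converge, with $\beta$ bounded away from zero. The limit would be a GEV law, a contradiction.

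\section{Avalanche estimates}\label{app:aval}

A graft at $x$ adds $\Delta_x=|(x+A')\setminus A|\le a'$ sites, and at most $\min(a,a')$ sites $x$ have $\Delta_x>0$. For the right endpoint, Eq.~(\ref{eq:graft}) gives
\begin{equation}
R\dot V_m=\E\,g_m(r,a,r'),\qquad
g_m(r,a,k)=\sum_{j=0}^{a-1}\big[(r+(k-j)_+)^m-r^m\big].
\label{eq:g}
\end{equation}
Put $h=(a-1)/2$. Then $\E[r\mid a]\ge h$, with equality in the BS and sBS models. We write $M_k=\E a^k$. Since $a\le2(r+r_-)$ and $r_-$ is stochastically at most $r$, we have $M_3\asymp V_3=w\ell^3$.

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Let $\phi(a,k)=\sum_{j=0}^{a-1}(k-j)_+$, which is superadditive in $k$. Then
\[
\sum_x\Delta_x=\phi(a,r')+\phi(a,r'_-)\le\phi(a,a'-1).
\]
The last quantity counts the pairs $0\le j<a$, $0\le i<a'$ with $i>j$. So $\phi(a,a'-1)+\phi(a',a-1)\le aa'$, and $\dot R\le R/2$.

The function $g_3$ is convex and increasing in $r$, so $R\dot V_3\ge\E g_3(h,a,r')$. For $k\le h$,
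\[
g_3(h,a,k)=\sum_{i=1}^k(3h^2i+3hi^2+i^3)\ge h^2k^2+hk^3+k^3\ge ak^3 .
\]
For $k\ge h$, replacing $(k-j)_+$ by $k-j$ gives
\begin{equation}
g_3(h,a,k)\ge a\,[k^3+kh(h+1)-h^3]\ge ak^3 .
\label{eq:g3}
\end{equation}
Hence $\dot V_3\ge V_3$. In the other direction,
\[
R\dot V_3\le R\dot M_3\le RM_3+6M_2^2\le7RM_3 .
\]
The bounds on $\dot\ell/\ell$ follow. Those on $\dot t/t=\dot\ell/\ell+1-\dot R/R$ follow in turn.

Equation~(\ref{eq:mom}) holds for $(p,k)=(1,0)$ by definition. It holds for $p=0$ and $k\le3$ because $M_2^2\le RM_3$. For the remaining pairs we use induction on $p$, and on $k$ for fixed $p$. Expand
\[
\sum_{x\in A}D^p\big[(a+\Delta_x)^k-a^k\big]+\sum_{x\in A}\big[(D+D')^p-D^p\big](a+\Delta_x)^k .
\]
Bound $\sum_x\Delta_x^i$ by $aa'^i$, except that in the first sum we use $\sum_x\Delta_x\le a'^2$. The term $aD'^pa'^k$ occurs once and has mean $R\,\E[D^pa^k]$. The mean of every other term is a product of two moments already bounded, and is at most $Cw^2t^p\ell^{k+1}$. With $\Gamma=wt^p\ell^k$, we obtain
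\[
\frac{d}{ds}\E[D^pa^k]\le\E[D^pa^k]+C\Gamma .
\]
Now $\Gamma=V_3\ell^{k-3}$ for $p=0$, and $\Gamma=e^st^{p-1}\ell^k$ for $p\ge1$. In all remaining cases $\dot\Gamma\ge\frac54\Gamma$, so $\E[D^pa^k]/\Gamma$ stays bounded.
\end{proof}

In particular, $R$, $\ell$, $w$, and $t$ change by bounded factors when $s$ changes by one.

\begin{proof}[Proof of Lemma~\ref{lem:large}]
We have $\E[r^3;r<\ell/2]\le R\ell^2/4=V_3/4$. The Cauchy-Schwarz inequality then gives, at every level,
\[
\Pb(r\ge\ell/2)\ge(3V_3/4)^2/M_6\ge cw .
\]
Put $\ell_0=\ell(s-1)$, and suppose that $r\ge\ell_0/2$ at level $s-1$. A graft within distance $\ell_0/4$ of the right end, with $r'\ge\ell_0/2$, advances that end by at least $\ell_0/4$. During $[s-1,s]$, such grafts occur at rate at least $c\ell w/R=c$. Any fixed number of them therefore occurs with probability bounded below.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chi}]
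Let $s\ge1$. Given $a\ge\ell_0/2$ at level $s-1$, the mean duration added by level $s$ is at least $c\ell e^s/R=ct$. Hence $\E D^2\ge cwt^2$. By Eq.~(\ref{eq:mom}), each of the events $D<t/K$, $D>Kt$, and $a>K\ell$ contributes at most $Cwt^2/K$ to this moment. So for a fixed large $K$,
\begin{equation}
\Pb(t/K\le D\le Kt,\ a\le K\ell)\ge cw .
\label{eq:good}
\end{equation}

Grafts with $x+A'\subset A$ do not change any jump rate. Given all the other grafts, they form a Poisson process and add a compound Poisson variable to $D$. Consequently $\E\chi_\theta(A)\le\E e^{-\Lambda}$, where
\[
\Lambda=\int_0^s\frac{ds'}{R(s')}\,\E'\big[(1-\cos\theta D')\,(a(s')-a'+1)_+\big]
\]
and $\E'$ averages over an avalanche of level $s'$.

For small $|\theta|$, choose $s\ge2$ with $|\theta|Kt(s)=1$. The event $a(s-1)\ge2K\ell(s)$ has probability at least $cw$ by Lemma~\ref{lem:large}. On this event, Eq.~(\ref{eq:good}) shows that $[s-1,s]$ contributes at least $c\ell w/R=c$ to $\Lambda$.

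For the remaining $\theta$, choose $s=1$. Grafts with $D'=1$ have $a'\le a$ and probability bounded below. They give $\Lambda\ge c(1-\cos\theta)\ge c$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sym}]
It suffices to treat large $s$. For $k\ge a$, the middle term of Eq.~(\ref{eq:g3}) exceeds $ak^3$ by at least $ah^3$. By Lemma~\ref{lem:large} and Markov's inequality, the event $\ell\le a\le K\ell\le r'$ has probability at least $cw^2$ for a fixed large $K$. Thus $\dot V_3\ge V_3+cw^2\ell^4/R=(1+c)V_3$, and
\[
t=\ell^3e^s/V_3\le C\ell^3e^{-cs}.
\]

The function $g_2$ is affine in $r$, so symmetry gives $R\dot V_2=\E g_2(h,a,r')$. Direct summation yields
\[
ak^2-g_2(h,a,k)=
\begin{cases}
k(k-1)\,[h-(2k-1)/6],&k\le2h,\\
a(a-1)(a-2)/6,&k\ge2h.
\end{cases}
\]
In both cases this is at least $(n^3-n)/6$, where $n=\min(k,a-1)$. The event $\min(r,r')\ge\ell$ has probability at least $cw^2$, and $V_2\asymp w\ell^2$. Hence $\dot V_2\le(1-c)V_2$, and
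\[
t\asymp\ell^2e^s/V_2\ge c\ell^2e^{cs}.
\]
Since $\ln\ell\asymp s$, the lemma follows.
\end{proof}

\section{The sum-minimum recursion}\label{app:summin}

We prove Lemma~\ref{lem:profile}. All variables here are nonnegative and integrable. Convergence of laws is in the Wasserstein distance of order one.

\emph{The flow.} Grow a binary tree for a time $s$, with each branch splitting at rate $3/2$. Label each split ``sum'' with probability $2/3$ and ``minimum'' otherwise. Put i.i.d.\ copies of $X$ on the leaves, and let $\Phi_sX$ be the value at the root. Its law solves Eq.~(\ref{eq:summin}) without the last term, and depends continuously on the law of $X$.

Put $H_X(k)=\E\min(X,k)$, and write $X\preceq Y$ if $H_X\le H_Y$. This is the increasing concave order. The root value is an increasing, concave, homogeneous function of the leaves. So $\Phi_s$ preserves $\preceq$ and commutes with dilations.

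Let $B_pX$ equal $X$ with probability $p$, and $0$ otherwise. Substitution in the equation gives the exact identity
\begin{equation}
\Phi_sB_pX=B_{p(s)}\Phi_{s-2\ln[p(s)/p]}X\quad\text{in law},
\label{eq:thin}
\end{equation}
where $\dot p(s)=p(s)[1-p(s)]/2$ and $p(0)=p$. (Bernoulli leaves in the discrete tree are studied in Ref.~\cite{Mendonca}.) Since a sum is at least a maximum, $F_s=\Pb(\Phi_sX\le x)$ satisfies
\begin{equation}
\dot F_s\le-F_s(1-F_s)/2 .
\label{eq:logistic}
\end{equation}
If $X\not\equiv0$, then $F_s<1$ for $s>0$, and so $F_s\to0$.

\emph{An invariant amplitude.} The mean $m(s)=\E\Phi_s1$ satisfies $m/2\le\dot m\le m$. From $\Phi_s1\preceq m(s)$ we get $m(s+s')\le m(s)m(s')$, as in the discrete recursion~\cite{CDDS}.

The second moment $m_2$ satisfies $\dot m_2\le m_2/2+5m^2/2$, whence $m_2\le5m^2$. By the Paley-Zygmund inequality, $\Phi_s1$ dominates $B_{1/20}[m(s)/2]$. Equation~(\ref{eq:thin}) then gives $m(s+s')\ge c\,m(s)m(s')$. Therefore $m(s)\asymp e^{vs}$ for some $v\in[1/2,1]$. Define
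\[
\Psi_s=e^{-vs}\Phi_s,\qquad\Am(X)=\limsup_{s\to\infty}\E\Psi_sX .
\]
The functional $\Am$ is homogeneous, increasing for $\preceq$, and invariant under $\Psi_s$. By Eq.~(\ref{eq:thin}), $\Am(B_pX)=p^{2v}\Am(X)$. Since $H_{B_pX}=pH_X$, we get
\begin{equation}
cx\,\Pb(X\ge x)^{2v}\le\Am(X)\le C\,\E X,\qquad
\Big|\ln\frac{\Am(X)}{\Am(Y)}\Big|\le2v\,\sup_{k>0}\Big|\ln\frac{H_X(k)}{H_Y(k)}\Big| .
\label{eq:lip}
\end{equation}

The amplitude is continuous. Indeed, let $X_n\to X\not\equiv0$. Then $H_{X_n}\to H_X$ uniformly, and each ratio $H(k)/k$ is nonincreasing and at most one. So the supremum in Eq.~(\ref{eq:lip}) has upper limit at most $-\ln\Pb(X>0)$. Apply this to $\Psi_sX_n\to\Psi_sX$ and let $s\to\infty$.

The amplitude is also strictly increasing: if $X\not\equiv0$ is stochastically smaller than $Y$ and the laws differ, then $\Am(X)<\Am(Y)$. The proof trades a gain in the bulk against a loss in the tail, as in the stability theory of fronts~\cite{FM}. Choose $k_0$ with $H_X(k_0)<H_Y(k_0)$. This strict inequality survives $\Phi_s$, because the tree has no split with positive probability. By Eq.~(\ref{eq:logistic}), we may thus assume $\Pb(Y<2k_0)\le1/8$.

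The difference $H_Y-H_X$ is nondecreasing. So for small $\epsilon$ we have $H_{Y/(1+\epsilon)}\ge H_Y/(1+\epsilon)\ge H_X$ on $[k_0,\infty)$. For $k\le k_0$,
\[
H_{Y/(1+\epsilon)}(k)\ge H_Y(k)-\epsilon k/8\ge(1-\epsilon/4)H_X(k).
\]
Hence $\Am(Y)\ge(1+\epsilon)(1-\epsilon/4)^2\Am(X)>\Am(X)$.

\emph{The lattice perturbation.} Lemmas~\ref{lem:mom} and \ref{lem:large} give $\E X_s^k\le C_k\ell^k$ and $\Pb(X_s\ge\ell)\ge c$ for $s\ge1$. So $\Am(X_s)\asymp\ell$ and $H_{X_s}(k)\asymp\min(k,\ell)$.

Use the norm $\sum_n(1+n/\ell)|\nu_n|$. In it, the sum and minimum terms of Eq.~(\ref{eq:summin}) are bounded bilinear maps, and the last term is $O(1/R)$. By Gronwall's inequality, the laws of $X_{s+s'}$ and $\Phi_{s'}X_s$ differ in this norm by $O(e^{-s/2})$ for $0\le s'\le1$. By Eq.~(\ref{eq:lip}), so do the logarithms of their amplitudes. These errors are summable, so $\Am(e^{-vs}X_s)$ converges to some $\Am_\infty\in(0,\infty)$.

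In particular $\ell\asymp e^{vs}$, and $e^{-vs}X_s$ has bounded moments. Its set $\Omega$ of limit laws is compact, satisfies $\Psi_s\Omega=\Omega$, and has $\Am=\Am_\infty$ throughout.

\emph{Uniqueness of the limit.} Couple any two laws in $\Omega$ through their quantile functions. Choose a pair $X,Y$ that maximizes $\Am(\max(X,Y))$. Take $X^-,Y^-\in\Omega$ that $\Psi_1$ maps to $X,Y$, and feed i.i.d.\ copies of the coupled pair $(X^-,Y^-)$ into one tree. Then
\[
\max(X,Y)\ \le\ \max(\Psi_1X^-,\Psi_1Y^-)\ \le\ \Psi_1\max(X^-,Y^-).
\]
The first inequality is stochastic, and the second holds almost surely. By maximality and invariance, all three amplitudes are equal. By strict monotonicity, the second inequality is an almost sure equality. On the tree with a single sum, it reads
\[
\max(X_1^-+X_2^-,\,Y_1^-+Y_2^-)=\max(X_1^-,Y_1^-)+\max(X_2^-,Y_2^-).
\]
So $X^--Y^-$ cannot take both signs, and the maximal amplitude is $\Am_\infty$. Strict monotonicity now gives $X=\max(X,Y)=Y$ in law for every pair in $\Omega$. Thus $e^{-vs}X_s$ converges to a law $X$ fixed by every $\Psi_s$.

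\emph{Properties of the limit.} Differentiating $\E(\Phi_sX)^p=e^{vps}\E X^p$ at $s=0$ gives Eq.~(\ref{eq:identity}). Equation~(\ref{eq:logistic}) gives $F(e^{-vs})\le Ce^{-s/2}$, that is, $F(x)\le Cx^q$.

The masses $\nu_n$ are nonincreasing. Hence $X$ has a nonincreasing density $\nu_*$, and at its continuity points
\begin{equation}
n^{1-q}u_n\longrightarrow R_\infty\,x^{1-q}\nu_*(x)\qquad\text{as } s\to\infty\text{ with }ne^{-vs}\to x .
\label{eq:density}
\end{equation}
Lemma~\ref{lem:large} gives $\nu_*>0$. Finally, $u_n$ increases with the level, so $x^{1-q}\nu_*(x)$ is nonincreasing. \qed

\section{Coarse-graining method}\label{app:coarse}

We show that $T/t_L$ converges in law in the aBS model. Fix a small $\epsilon$, take the level with $\ell=\epsilon L$, and put $h=R/L$. As $L\to\infty$, we have $h\to0$ and $\tau/t_L\to\epsilon^q$. Also $e^s=h\tau$. Let $\hat T$ be the stationary correlation time of the coarse dynamics at this level.

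\emph{Step 1: reduction to the coarse dynamics.} In this step, $o(\cdot)$ refers to convergence in probability as $L\to\infty$ and then $\epsilon\to0$. Equation~(\ref{eq:exp}) gives $\E D^2\le C\bar D\tau$ on the ring.

Let $I$ be uniform on $\{1,\dots,k\}$, with $k=\lceil\sqrt{\tau t_L}/\bar D\rceil$. Let $S$ be the time at which avalanche $I$ starts. Then $\E S=o(t_L)$. The quantity $n+T(n)-T(0)$ is nonnegative, is nondecreasing in $n$, and has mean $n$. Hence $T(S)=T+o(t_L)$.

Seen from avalanche $I$, the sequence of avalanches and states has density $(k\bar D)^{-1}\sum_{i=1}^kD_{-i}$ with respect to its stationary law. The variance of this density is $O(\sqrt{\tau/t_L})$. So the number $\hat n$ of avalanches needed to cover the ring after time $S$ is close to $\hat T$ in total variation.

By Kolmogorov's maximal inequality, the partial sums of the next $O(t_L/\bar D)$ durations stay within $O(\sqrt{\tau t_L})$ of their means. Together with Eq.~(\ref{eq:Dbar}), this gives
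\[
T/t_L=\bar D\hat n/t_L+o(1)=\epsilon^q\,h\hat n+o(1).
\]
If $h\hat T$ converges in law for arbitrarily small fixed $\epsilon$, the laws of $T/t_L$ therefore form a Cauchy sequence. We prove this convergence next, with constants that may depend on $\epsilon$.

\emph{Step 2: reduction to one cycle.} A coarse step refreshes $[x,x+a-1]$, where $x$ is the minimal site and the lengths $a$ are i.i.d. By Eq.~(\ref{eq:density}),
\[
\Pb(a>yL)/h\to\psi(y)
\]
at the continuity points of $\psi$, a rescaled copy of $\nu_*$. We choose $\epsilon$ so that $1$ is such a point.

The configuration is i.i.d.\ after each spanning step. Start from such a configuration, and let $Z$ be the geometric number of steps up to the next spanning one. Then $h\E Z\to1/\psi(1)$. For a bounded Lipschitz function $g$, regeneration gives
\[
\E g(h\hat T)=\frac{\E W_L}{h\E Z},\qquad W_L=h\sum_{i=0}^{Z-1}g\big(h\hat T(i)\big),
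\]
where $\hat T(i)\le Z-i$ is the cover time after step $i$. Since $|W_L|\le ChZ$, it suffices to prove that $W_L$ converges in law.

\emph{Step 3: only low values are selected.} We use locking thresholds~\cite{MZ}. Given the past selections, the fitnesses are $Y_x$ plus independent exponentials. Here $Y_x$ is the largest minimum selected since $x$ was last refreshed, or zero if there is none. The next minimum $m$ raises $\sum_xY_x$ by $\sum_x(m-Y_x)_+$, which is a unit exponential. At that moment the sum is at least $Lm$, and the refresh can only lower it.

By Wald's identity, the largest minimum of the cycle thus has mean at most $\E Z/L\le C/R$. Call a value \emph{low} if it is at most $K/R$. With probability at least $1-C/K$, only low values are selected during the cycle. From now on constants may also depend on $K$.

\emph{Step 4: removal of the short steps.} Attach to every value, in advance, the length it would use if selected and the values it would then create, and continue recursively. Fix a small continuity point $\delta$ of $\psi$. Call a value or a step \emph{long} if its length exceeds $\delta L$, and \emph{short} otherwise. By Lemma~\ref{lem:profile}, for large $L$,
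\[
\psi(\delta)\asymp\delta^{q-1},\qquad
\rho:=\E[a;a\le\delta L]/R\le\Pb(X_s\le\delta L)\le C\delta^q .
\]

Define the \emph{skeleton} as the dynamics that sees only the low long values. Stop it at its first spanning step, or when no such value remains. Let $N$ be its number of steps, and $N'$ the number of low long values that appear in it. Its lengths are i.i.d.\ with the law of $a$ given $a>\delta L$. So $\E N\le C\psi(\delta)$, and the mean total refreshed length is $O(L)$. It follows that $\E N'\le C\psi(\delta)$.

Call a site \emph{special} if it carries one of these $N'$ values, or immediately follows the right end of a skeleton interval. Let $\mathcal S$ consist of the low short values that are present initially or are created by skeleton steps, together with their descendants through low short values.

Condition on the skeleton. The expected number of first-generation members of $\mathcal S$ whose interval contains a given site is at most $2K\rho(N+1)$. Each further generation multiplies this bound by $K\rho$, which is below $1/2$ for small $\delta$. Two things can go wrong: an interval of $\mathcal S$ may contain a special site, or a member of $\mathcal S$ may have a low long child. The conditional probability of either is at most
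\[
C\rho\,(N+1)\,[N+N'+\psi(\delta)] .
\]
This is $O(\delta^{3q-2})$ in probability. It tends to zero with $\delta$ because $q>2/3$.

Suppose that neither occurs and that only low values are selected. By induction on the steps, the short steps belong to $\mathcal S$, and they neither create nor erase a low long value. The long steps are therefore exactly those of the skeleton. Moreover, a stretch of consecutive steps covers the ring only if its long steps do. Otherwise the long steps miss a special site, and no short step reaches it.

\emph{Step 5: the limit.} Let $J_j$ be the number of skeleton steps after the $j$th that are needed to cover the ring. Put
\[
W_{L,K,\delta}=\frac1{\psi(\delta)}\sum_{j=0}^{N-1}g\Big(\frac{J_j}{\psi(\delta)}\Big),
\]
and set it to zero if the skeleton stops without spanning.

The number of long steps among the first $i$ coarse steps is binomial. Divided by $\psi(\delta)$, it differs from $hi$ by $O(\psi(\delta)^{-1/2})$ in probability, uniformly for bounded $hi$, once $L$ is large. By Step 4, the completion times $h[i+\hat T(i)]$ and $(j+J_j)/\psi(\delta)$ differ only through this change of clock. Both are nondecreasing, so they are close in $L^1$ as functions of the rescaled starting time. Hence $W_L-W_{L,K,\delta}$ is arbitrarily small in probability if we take $K$ large, then $\delta$ small, and then $L$ large.

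Finally, fix $K$ and $\delta$. Divide positions and lengths by $L$, and multiply fitnesses by $R$. The low long values created on an interval then converge to a Poisson process of finite intensity. It is uniform in position and in fitness on $[0,K]$, and its length intensity is $-d\psi$ on $(\delta,\infty)$.

The limiting skeleton makes finitely many steps. Positions and fitnesses have densities, so almost surely there are no ties and no interval ends exactly where another begins. Thus $(N,J_0,\dots,J_{N-1})$ converges in law, and so does $W_{L,K,\delta}$. Therefore $W_L$ converges in law, as required. \qed

\begin{thebibliography}{99}
\bibitem{BTW} P. Bak, C. Tang, and K. Wiesenfeld, Phys. Rev. Lett. \textbf{59}, 381 (1987).
\bibitem{BS} P. Bak and K. Sneppen, Phys. Rev. Lett. \textbf{71}, 4083 (1993).
\bibitem{CSY} R. Chhimpa, A. Singh, and A. C. Yadav, \emph{Correlation time in extremal self-organized critical models}, Eur. Phys. J. B (2025), doi:10.1140/epjb/s10051-025-00988-1; arXiv:2501.03705.
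\bibitem{Chupeau} M. Chupeau, O. B\'enichou, and R. Voituriez, Nat. Phys. \textbf{11}, 844 (2015).
\bibitem{PMB} M. Paczuski, S. Maslov, and P. Bak, Phys. Rev. E \textbf{53}, 414 (1996).
\bibitem{Maslov} S. Maslov, Phys. Rev. Lett. \textbf{77}, 1182 (1996).
\bibitem{MZ} R. Meester and D. Znamenski, Ann. Probab. \textbf{31}, 1986 (2003); Commun. Math. Phys. \textbf{246}, 63 (2004).
\bibitem{HenardZd} O. H\'enard, \emph{Avalanche sharpness and the stationary state of the Bak--Sneppen model on $\mathbb Z^d$}, arXiv:2611.21862.
\bibitem{MDMZ} S. Maslov, P. De Los Rios, M. Marsili, and Y.-C. Zhang, Phys. Rev. E \textbf{58}, 7141 (1998).
\bibitem{Henard} O. H\'enard, \emph{Critical avalanche tails in the one-dimensional anisotropic Bak--Sneppen model}, arXiv:2608.10992.
\bibitem{HJ} B. M. Hambly and J. Jordan, Adv. Appl. Probab. \textbf{36}, 824 (2004).
\bibitem{AC} A. Auffinger and D. Cable, \emph{Pemantle's min-plus binary tree}, arXiv:1709.07849.
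\bibitem{CDDS} X. Chen, B. Derrida, T. Duquesne, and Z. Shi, \emph{The distance on the slightly supercritical random series-parallel graph}, Adv. Appl. Probab.
\bibitem{DHLZ} R. Ding, Z. He, Y. Liang, and Y. Zheng, \emph{Distance and resistance on random series-parallel graphs: logarithmic speeds and near-critical asymptotics}, arXiv:2609.23802.
\bibitem{Mendonca} J. R. G. Mendon\c{c}a, \emph{Finite-depth scaling and an exact Bernoulli-leaf identity for the min-plus process on the binary tree}, arXiv:2608.12295.
\bibitem{Manna} S. S. Manna, Phys. Rev. E \textbf{80}, 021132 (2009).
\bibitem{FSB} H. Flyvbjerg, K. Sneppen, and P. Bak, Phys. Rev. Lett. \textbf{71}, 4087 (1993).
\bibitem{deBoer} J. de Boer, B. Derrida, H. Flyvbjerg, A. D. Jackson, and T. Wettig, Phys. Rev. Lett. \textbf{73}, 906 (1994).
\bibitem{ER} P. Erd\H{o}s and A. R\'enyi, Publ. Math. Inst. Hung. Acad. Sci. \textbf{6}, 215 (1961).
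\bibitem{FM} P. C. Fife and J. B. McLeod, Arch. Ration. Mech. Anal. \textbf{65}, 335 (1977).
\end{thebibliography}

\end{document}
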